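\documentclass[a4paper,12pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}

\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\Z{\mathbb{Z}}
\def\N{\mathbb{N}}
\def\Q{\mathbb{Q}}
\def\K{\mathbb{K}}
\def\OO{\mathcal{O}}
\def\m{\mathfrak{m}}
\def\st{\operatorname{st}}
\def\dist{\operatorname{dist}}

\newtheorem{definition}{Definition}
\newtheorem{example}{Example}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}

\title{On the finite cyclicity of period domains\\ in any dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $X_0$ be a polynomial vector field on $\R^d$ with $d-1$ independent rational first integrals. We prove that the number of limit cycles born from its regular closed orbits under a polynomial deformation is bounded in terms of the dimension and the degrees only, at whatever order of perturbation they appear. The bound remains valid when the cycles approach the singular locus, and their periods grow, like a small power of the size of the deformation. A similar theorem holds for analytic families on manifolds.
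\end{abstract}

\section{Statement of the result}

Let $X$ be a real analytic vector field on a connected analytic manifold $S$ of dimension $d\geq 2$, equipped with a Riemannian metric. A \emph{limit cycle} of $X$ is a closed orbit which is an isolated fixed point of its first return map. Given analytic functions $f_1,\dots,f_{d-1},g$ on $S$, put
$$
H=\Big(\frac{f_1}{g},\dots,\frac{f_{d-1}}{g}\Big),\qquad \omega_i=g\,df_i-f_i\,dg,\qquad
\vartheta=|g|\,|X|\,|\omega_1\wedge\dots\wedge\omega_{d-1}| .
$$
The function $\vartheta$ vanishes on the singular locus, which consists of the zeros of $X$, the zeros of $g$ and the critical points of $H$.

\begin{definition}
The field $X$ is integrable, with first integral $H$, if $\omega_i(X)\equiv0$ for all $i$. A closed orbit is regular if $\vartheta>0$ along it. The union $\Pi$ of the regular closed orbits of an integrable field is its period domain.
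\end{definition}

For a plane Hamiltonian field, $\Pi$ is the union of all open period annuli. Our main results concern fields which are only approximately integrable.

\begin{theorem}\label{main1}
For all $d,n$ there is an integer $N=N(d,n)$ with the following property. Let $X,f_1,\dots,f_{d-1},g$ be polynomial on $\R^d$, of degree at most $n$ and with coefficients in $[-1,1]$. Let $0<\delta\leq 1/2$, and suppose that the coefficients of the polynomials $\omega_i(X)$ do not exceed $\delta^N$ in modulus. Then $X$ has at most $N$ limit cycles of period $\leq1/\delta$ contained in $\{|x|\leq 1/\delta,\ \vartheta\geq\delta\}$.
\end{theorem}

\begin{theorem}\label{main2}
Let $X_p,f_1,\dots,f_{d-1},g$ be analytic on $S$ and depend analytically on a parameter $p$ in a neighborhood of a closed cube $P\subset\R^m$. Let $D\subset S$ be compact with non-empty interior. There is an integer $N$ with the following property. If $p\in P$, $0<\delta\leq1/2$ and $|\omega_i(X_p)|\leq\delta^N$ on $D$ for all $i$, then $X_p$ has at most $N$ limit cycles of period $\leq 1/\delta$ contained in $D\cap\{\vartheta(p,\cdot)\geq\delta\}$.
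\end{theorem}

For a fixed $\delta$, finiteness statements of this kind follow from Gabrielov's theorem \cite{gab,fp}. The point is that $N$ does not depend on $\delta$. Letting $\delta$ tend to zero we obtain a bound for the cyclicity (Definition \ref{cyc}).

\begin{corollary}\label{cor}
Let $X_0$ be integrable. A relatively compact invariant part of its period domain has finite cyclicity in every analytic deformation $X_\lambda$. If $X_\lambda,f_i,g$ are polynomial of degree at most $n$ on $\R^d$, then the cyclicity of the whole period domain is at most $N(d,n)$.
\end{corollary}

Relative compactness is meant in $S$, so the orbits may accumulate on arbitrarily degenerate singularities. The second assertion is the existential form of the infinitesimal Hilbert 16th problem, in every dimension and to all orders of perturbation.

The first assertion, for $d=2$ and an analytic first integral with isolated critical points, is due to Gavrilov and Novikov \cite[Theorem 1]{gn}. It is a special case of Roussarie's finite cyclicity conjecture \cite{rous}. Uniform bounds for the zeros of the \emph{first} Poincar\'e--Pontryagin function go back to Varchenko \cite{var} and Khovanskii \cite{kho}. In the plane they were made explicit in \cite{bny} and polynomial in \cite{dls}. For the function of order $k$ there is a bound which grows with $k$ \cite{bn}. A recent preprint \cite{oai} asserts that the Hilbert numbers are finite, which implies the case $d=2$ of Theorem \ref{main1}. We do not use it, and its statement covers neither analytic families nor $d\geq3$.

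For $d\geq3$ no unconditional bound exists. Bobie\'nski and \.Zo\l\k{a}dek \cite{bz} showed that, in a higher dimensional space, infinitely many limit cycles can be born even from an invariant plane with Hamiltonian dynamics. Examples \ref{ex1} and \ref{ex2} below show that already for $d=3$ we need both the first integrals and a power relation between $\delta$ and the size of the deformation. Our constants $N$ are not effective. We do not treat Darboux first integrals with irrational exponents, and we do not settle Roussarie's conjecture for closed annuli.

The proof in \cite{gn} reduces the problem to a one-parameter deformation \cite{gav0} and then studies the first non-zero term of the displacement function. For $d\geq3$ the displacement is a vector, and its first non-zero term may vanish along a curve or a surface. The limit cycles are then determined by further terms, of an order which is not known in advance. We therefore work with the whole Taylor series. Its coefficients are iterated integrals, as in \cite{gav}, and so they are polynomials in subanalytic functions and their logarithms \cite{clr,cm}. The main step, Theorem \ref{th3}, is a Gabrielov type theorem on non-compact domains for maps with such Taylor coefficients. The map itself is not assumed to be definable in any o-minimal structure.

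To prove Theorem \ref{th3} we pass to a nonstandard extension of $\R$. There we split each point into an infinitesimal and a principal part, in a way compatible with logarithms. We then combine the Bautin ideal with the elimination method of Denef and van den Dries \cite{dd}. This shows that all the zeros lie in a field of small cardinality, which forces their number to be finite.

Section \ref{s2} contains the proof of Corollary \ref{cor} and the examples. In section \ref{s3} we reduce Theorems \ref{main1} and \ref{main2} to Theorem \ref{th3}. The latter is proved in sections \ref{s4} and \ref{s5}, the logical order being
$$
\{\mbox{Lemmas \ref{section}, \ref{qa}, \ref{division}}\}\Rightarrow\mbox{Lemma \ref{bautin}}\Rightarrow\mbox{Proposition \ref{key}}\Rightarrow\mbox{Theorem \ref{th3}},
$$
$$
\mbox{Theorem \ref{th3}}\Rightarrow\mbox{Theorem \ref{main2}}\Rightarrow\mbox{Theorem \ref{main1}}.
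$$

\section{Cyclicity and oscillation in higher dimension}\label{s2}

\begin{definition}\label{cyc}
Let $X_\lambda$, $\lambda\in(\R^m,0)$, be an analytic family, $K$ a compact invariant set of $X_0$, and $T>0$. Denote by $c(K,T)$ the least $c$ such that, for some neighborhood of $K$ and all small $\lambda$, at most $c$ limit cycles of $X_\lambda$ of period $\leq T$ lie in this neighborhood. The cyclicity of an invariant set $\Pi$ is the supremum of $c(K,T)$ over all $T$ and all compact invariant $K\subset\Pi$.
\end{definition}

For an open period annulus on a surface this is the usual notion, because the closed orbits near $K$ have bounded periods.

\begin{proof}[Proof of Corollary \ref{cor}]
Given $K$ and $T$, take $\delta\leq\min(1/2,1/T)$ so small that $\vartheta>\delta$ on $K$ at $\lambda=0$, and in the polynomial case also $|x|<1/\delta$. These inequalities persist near $K$ for small $\lambda$, and $\omega_i(X_\lambda)\to0$ as $\lambda\to0$. In the analytic case apply Theorem \ref{main2}, with $D$ a compact neighborhood of the closure of the given part of $\Pi$. In the polynomial case apply Theorem \ref{main1}, having first multiplied $X_\lambda,f_i,g$ by a small constant. In both cases $c(K,T)\leq N$.
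\end{proof}

It is asked in \cite{gn} whether, on a surface, the assumptions on the first integral can be removed. In dimension three they cannot.

\begin{example}\label{ex1}\rm
On $(\R/2\pi\Z)^2\times\R$ consider
$$
\dot\theta=\cos\varphi,\qquad\dot\varphi=h,\qquad\dot h=\lambda\cos\theta .
$$
For $\lambda=0$ the relatively compact domain $0<h<1$ is filled with closed orbits. The first integrals are $h$ and $\psi=\theta-h^{-1}\sin\varphi$. In the coordinates $(h,\psi)$ the displacement on the section $\varphi=0$ equals
$$
2\pi\lambda\,\big(h^{-1}J_0(1/h)\cos\psi,\ -h^{-3}J_1(1/h)\sin\psi\big)+O(\lambda^2),
$$
where $J_0$ and $J_1=-J_0'$ are Bessel functions. The zeros of $J_0$ are simple, so every point with $\psi=0$, $J_0(1/h)=0$ is a non-degenerate zero of the leading term. The cyclicity of the domain is therefore infinite.
\end{example}

\begin{example}\label{ex2}\rm
The Lorenz field $L=(10(y-x),\,28x-y-xz,\,xy-\frac83z)$ has infinitely many hyperbolic closed orbits, as follows from \cite{tuc}. On each of them $z>0$, since $q=z-x^2/20$ satisfies $\dot q=-\frac83q+\frac{13}{15}x^2$. The field $X_\lambda=\lambda^2L(\cdot/\lambda)$ is $O(\lambda)$-close to $(0,-xz,xy)$, which has the first integrals $x$ and $y^2+z^2$. Each closed orbit of $L$ gives a closed orbit of $X_\lambda$ whose period is of order $\lambda^{-1}$ and on which $\vartheta$ is of order $\lambda^3$. Taking $\delta=\lambda^4$, we see that no bound holds in Theorem \ref{main1} if $\delta^N$ is replaced by $\delta^{1/5}$.
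\end{example}

\section{Reduction to a problem on analytic functions}\label{s3}

From now on \emph{subanalytic} means globally subanalytic. A function is \emph{constructible} if it is a polynomial in subanalytic functions and logarithms of positive subanalytic functions. We use the following theorem of \cite{clr}, \cite[Theorem 1.3]{cm}: if $\phi$ is subanalytic on $A\times\R^l$ and $\phi(a,\cdot)$ is integrable for every $a\in A$, then $a\mapsto\int\phi(a,t)\,dt$ is constructible.

Let $B\subset\R^m$ be a closed subanalytic set and $A\subset B\times\R^d$ a subanalytic set. Suppose that for each $a\in A$ we are given a number $0<\rho(a)\leq1/2$ and a holomorphic map $F_a:U_a\to\C^l$, real at real points. Here $U_a\subset\C^{m+d}$ is the open polydisc with center $a$ and radius $\rho(a)$. Assume that
\begin{itemize}
\item[(a)] $|a|\leq1/\rho(a)$ and $|F_a|\leq1/\rho(a)$;
\item[(b)] every $a'\in(B\times\R^d)\cap U_a$ belongs to $A$, and $F_a$, $F_{a'}$ have the same germ at $a'$;
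\item[(c)] for every $\alpha\in\N^{m+d}$ the map $a\mapsto(\partial^\alpha F_a)(a)$ is constructible on $A$.
\end{itemize}

\begin{theorem}\label{th3}
There is an integer $N$ with the following property. If $0<\delta\leq1/2$, $b\in B$, $p\in\R^m$ and $|p-b|\leq\delta^N$, then there are at most $N$ points $x$ such that $(b,x)\in A$, $\rho(b,x)\geq\delta$, and $x$ is an isolated real zero of $F_{(b,x)}(p,\cdot)$.
\end{theorem}

In the rest of this section we deduce Theorems \ref{main1} and \ref{main2}. We work in the setting of Theorem \ref{main2}. The letter $C$ denotes various positive constants which depend only on the family and on $D$. As $\delta\leq1/2$, constant factors are absorbed in powers of $\delta$.

By \cite{gra} we may assume that $S$ is a closed analytic submanifold of a Euclidean space with coordinates $z_j$, and we use the induced metric. Let $D'\supset D$ be the intersection of $S$ with a large open ball. Choose finitely many analytic charts $(-2,2)^d\to D'$, each extending to a neighborhood of the closed cube, such that the images of $[-1,1]^d$ cover $D$.

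Let $B$ be the set of $p\in P$ for which all $\omega_i(X_p)$ vanish identically. It is the common zero set of the analytic functions $p\mapsto\omega_i(X_p)(x)$, $x\in D$, and finitely many of them suffice on the compact cube $P$. If $B$ is empty, Theorem \ref{main2} is vacuous for large $N$. Otherwise the \L ojasiewicz inequality shows that, for any given $M$ and all sufficiently large $N$, its hypothesis implies
\begin{equation}\label{close}
|p-b|\leq\delta^M\quad\mbox{for some } b\in B .
\end{equation}

\subsection{The first return map}

Consider the cross-sections $\Sigma_{p,y}=\{z\in S:\langle z-y,X_p(y)\rangle=0\}$. Let $b\in B$, $y_0\in D'$ and $\vartheta(b,y_0)\geq\delta$. The three factors of $\vartheta$ are bounded above, so each is at least $\delta^C$. The kernel of $dH_b(y_0)$ is spanned by $X_b(y_0)$. Hence the map
$$
z\mapsto\big(\langle z-y_0,X_b(y_0)\rangle,\ H_b(z)\big)
$$
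has Jacobian at least $\delta^C$ in modulus at $y_0$. The data $X,f_i,g$ are holomorphic in a fixed complex neighborhood of $P\times\bar{D'}$. By the Cauchy estimates and the inverse function theorem, the above map is a coordinate system in the $\delta^C$-neighborhood of $y_0$. For the same reason there is a unique point $\Lambda(p,y,h)\in\Sigma_{p,y}$ near $y_0$ at which $H_p=h$. The map $\Lambda$ is holomorphic and bounded in the $\delta^C$-neighborhood of $(b,y_0,H_b(y_0))$.

Let $\gamma\subset D'$ be a closed orbit of $X_b$ on which $\vartheta(b,\cdot)\geq\delta$ and $H_b=h_0$. Write it as $y(\tau)$, where $\tau\in\R/T\Z$ is the time. The curves of a bounded subanalytic family have uniformly bounded length, by the Crofton formula. Together with the coordinate systems above this gives $\delta^C\leq T\leq\delta^{-C}$. Consider the tube
\begin{equation}\label{tube}
(\tau,h)\mapsto z=\Lambda(p,y(\tau),h),\qquad|h-h_0|<\delta^{C},\quad|p-b|<\delta^{C},
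\end{equation}
where the radius for $h$ is chosen first. For real $p$ it is an embedding, and its image contains the $\delta^C$-neighborhood of $\gamma$. Indeed, it is a local diffeomorphism at the scale $\delta^C$, and the coordinate systems show that two close points of $\gamma$ are joined by a short arc of $\gamma$.

Differentiating $\langle z-y,X_p(y)\rangle=0$ along a trajectory of $X_p$ gives
$$
\dot\tau=\frac{\langle X_p(z),X_p(y)\rangle}{\langle X_b(y),X_p(y)\rangle-\langle z-y,\,dX_p(y)X_b(y)\rangle},
$$
so that $|\dot\tau-1|\leq1/2$ after decreasing the radii. The trajectories are thus the solutions of
\begin{equation}\label{ode}
\frac{dh}{d\tau}=\Psi(b,y(\tau);p,h),\qquad\Psi=\frac{(X_pH_p)(z)}{\dot\tau}.
\end{equation}
The function $\Psi$ is holomorphic and bounded by $\delta^{-C}$ for complex $p,h$ as in (\ref{tube}) and $|\operatorname{Im}\tau|<\delta^C$. It vanishes for $p\in B$, whence $|\Psi|\leq\delta^{-C}|p-b|$ by the Schwarz lemma. After decreasing the radii once more, the solutions exist for one turn. The return map $R$ of (\ref{ode}) is then holomorphic and satisfies
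\begin{equation}\label{nearid}
|R(p,h)-h|+|\partial_hR(p,h)-\mathrm{id}|\leq\delta^{-C}|p-b| .
\end{equation}

Fix one of the charts. Let $A$ be the set of $(b,x)\in B\times(-2,2)^d$ such that the orbit $\gamma$ of $X_b$ through $x$ is closed, regular and contained in $D'$. This means that the connected component through $x$ of the curve
$$
\{y\in D':\ \vartheta(b,y)>0,\ H_b(y)=H_b(x)\}
$$
is compact. By cell decomposition, the components of the fibers of a subanalytic family form a subanalytic family. Hence $A$ and the family of orbits $\gamma=\gamma(b,x)$ are subanalytic.

For $a=(b,x)\in A$ and $(p,x')$ near $a$, follow the trajectory of $X_p$ from $x'$ once along $\gamma$, until it meets $\Sigma_{p,x'}$ at a point $x''$. Put
$$
F_a(p,x')=H_p(x'')-H_p(x') .
$$
Thus $F_a(p,x')=0$ exactly when the trajectory closes up after one turn. Let $\delta(a)$ be the least of the following numbers: $1/2$, the minimum of $\vartheta(b,\cdot)$ on $\gamma$, the distance from $\gamma$ to $S\setminus D'$, and the distance from $x$ to the boundary of the cube. The estimates above show that (a) holds with $\rho(a)=\delta(a)^C$. So does (b): for $p=b'\in B$ the solutions of (\ref{ode}) are constant, and they give simple closed regular orbits in the embedded tube.

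\subsection{Taylor coefficients as iterated integrals}

\begin{lemma}\label{constructible}
The maps $F_a$ satisfy {\rm(c)}.
\end{lemma}

\begin{proof}
Take $y(0)=x$. The Taylor coefficients of $\Psi(b,y;p,h)$ at $(p,h)=(b,H_b(y))$ are obtained from the data by implicit differentiation. They are therefore subanalytic functions of $(b,y)$. With $V(\tau)=\Psi(b,y(\tau);p,h)\cdot\partial_h$ we have the formal expansion
$$
R(p,h)=h+\sum_{l\geq1}\ \int_{0<\tau_1<\dots<\tau_l<T}V(\tau_1)\cdots V(\tau_l)\,h\ d\tau_1\dots d\tau_l .
$$
The $l$th term is $O(|p-b|^l)$. Each Taylor coefficient of $R$ at $(b,H_b(x))$ is thus a finite linear combination of integrals
\begin{equation}\label{iter}
\int_{0<\tau_1<\dots<\tau_l<T}\psi_1(b,y(\tau_1))\cdots\psi_l(b,y(\tau_l))\,d\tau_1\dots d\tau_l ,
\end{equation}
where the $\psi_i$ are subanalytic, and continuous on $\gamma$.

The order of points on $\gamma\setminus\{x\}$ is subanalytic, jointly with $(b,x)$. Indeed, $y$ precedes $y'$ if and only if $y$ lies on the component of $\gamma\setminus\{x,y'\}$ which leaves $x$ in the direction $X_b(x)$. Partition $\gamma$ according to the first $j$ for which $X_bz_j\neq0$, and use $z_j$ as the variable of integration on that part, summing over the finitely many preimages. Then (\ref{iter}) becomes a finite sum of integrals over $\R^l$ of integrable subanalytic functions. Hence it is constructible on $A$.

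Finally, the germ of $F_a$ is obtained from $R$ by composing with the local transitions from $x'$ to $\Sigma_{p,x}$ and from $\Sigma_{p,x}$ to $\Sigma_{p,x'}$, and subtracting $H_p(x')$. The Taylor coefficients of these local maps are subanalytic in $a$.
\end{proof}

\subsection{Proof of Theorems \ref{main1} and \ref{main2}}

\begin{lemma}\label{oneturn}
Assume {\rm(\ref{close})} with $M$ sufficiently large. Let $\Gamma\subset D\cap\{\vartheta(p,\cdot)\geq\delta\}$ be a limit cycle of $X_p$ of period $\leq1/\delta$, and let $x\in\Gamma$ lie in the cube $[-1,1]^d$ of the chart. Then $a=(b,x)\in A$, $\rho(a)\geq\delta^C$, and the real zero set of $F_a(p,\cdot)$ coincides with $\Gamma$ near $x$. The constant $C$ does not depend on $M$.
\end{lemma}

\begin{proof}
Put $h_0=H_b(x)$. On $\Gamma$ we have $\vartheta(b,\cdot)\geq\delta/2$ and $|X_pH_b|\leq\delta^{M-C}$, hence also $|H_b-h_0|\leq\delta^{M-C}$. Recall that $\Lambda(b,z,H_b(z))=z$. It follows that the map $z\mapsto\Lambda(b,z,h_0)$, $z\in\Gamma$, is $\delta^{M-C}$-close to the inclusion, together with its first derivative. It is thus an immersion of a circle into the regular part of the curve $H_b=h_0$, and it fixes $x$. Its image is a closed orbit $\gamma$ of $X_b$. This proves that $a\in A$ and $\rho(a)\geq\delta^C$.

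The cycle $\Gamma$ lies in the tube of $\gamma$ and makes $\nu\leq2/(\delta T)\leq\delta^{-C}$ turns. It gives a periodic orbit of $R(p,\cdot)$ with successive increments $\Delta_0,\dots,\Delta_{\nu-1}$, whose sum is zero. By (\ref{nearid}), $|\Delta_{i+1}-\Delta_i|\leq\delta^{M-C}|\Delta_i|$. For large $M$ this gives $|\Delta_i-\Delta_0|\leq|\Delta_0|/2$ for all $i<\nu$. Hence $\Delta_0=0$ and $\nu=1$. So $R(p,\cdot)$ is the first return map of $\Gamma$, and the last claim follows because the fixed point is isolated.
\end{proof}

On each limit cycle $\Gamma$ counted in Theorem \ref{main2}, choose a non-constant coordinate $z_j$ and a point $x$ where it is maximal. By analyticity, $x$ is an isolated zero of $X_pz_j$ on $\Gamma$. By Lemma \ref{oneturn} it is, in a suitable chart, an isolated zero of the map $(F_a,X_pz_j)$. This map again satisfies (a), (b) and (c). Different cycles give different points, and there are finitely many charts and indices $j$. Theorem \ref{main2} now follows from Theorem \ref{th3}, applied with $\delta^C$ in place of $\delta$, on taking $M$ large enough.

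To obtain Theorem \ref{main1}, let $S=D=\R^d\cup\{\infty\}$ be the sphere, and let $p$ be the list of all coefficients of $X,f_i,g$. Put $\chi=(1+|x|^2)^{-n}$. Then $\chi X,\chi f_i,\chi g$ extend analytically to $S$, and $\omega_i(X)$ is replaced by $\chi^3\omega_i(X)$, which is bounded by $C\delta^N$. In the ball $|x|\leq1/\delta$ the periods and the function $\vartheta$ change by factors between $\delta^C$ and $\delta^{-C}$. Theorem \ref{main2}, applied with $\delta^C$ in place of $\delta$, gives the result.

\section{Tame power series}\label{s4}

The word \emph{definable} refers to the structure $\R_{an,\exp}$. It is o-minimal and has analytic cell decomposition \cite{dm,dmm}, and constructible functions are definable.

Let $\K={}^*\R$ be the real line of a $(2^{\aleph_0})^+$-saturated nonstandard universe. We use the transfer principle, and the fact that an infinite internal set has cardinality greater than $2^{\aleph_0}$. Stars on standard sets and functions are omitted. Fix a convex subring $\OO$ with $\R\subset\OO\subsetneq\K$, and let $\m$ be its maximal ideal.

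\subsection{A field of principal parts}

Call a subfield of $\K$ \emph{analytic} if it contains $\R$ and is closed under subanalytic functions. Such a field is real closed.

\begin{lemma}\label{section}
There is an analytic field $k$, closed under the logarithm of positive elements, such that $\OO=k\oplus\m$.
\end{lemma}

\begin{proof}
We adapt the construction of logarithmically closed extensions in \cite{dmm}. Let $v$ be the valuation of $\K$ whose ring consists of the finite elements. Write $vk$ for the value group of $k$, and $k\langle a\rangle$ for the analytic field generated by $k$ and $a$. We use the following result of \cite[Section 3]{dmm}: if $k$ is analytic, then $v(k\langle a\rangle)$ is the $\Q$-span of $v(k(a))$. For $a\notin k$ this is the span of $vk$ and of the values $v(a-\beta)$, $\beta\in k$, since $k$ is real closed. In particular it equals $vk\oplus\Q v(a)$ if $v(a)\notin vk$.

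Put $\Delta=v(\OO^\times)$. A subfield lies in $\OO$ if and only if its value group lies in $\Delta$. An analytic field is closed under $\log$ as soon as its value group is spanned by the values of positive elements whose logarithms it contains. This is because $\log$ is subanalytic on each compact interval of positive reals.

By Zorn's lemma there is a maximal analytic field $k\subset\OO$ closed under $\log$. Maximality has two consequences.
\begin{itemize}
\item[(i)] If $\beta\in k$ and $e^\beta\in\OO^\times$, then $v(e^\beta)\in vk$. Otherwise $k\langle e^\beta\rangle$ would be a larger field of the same kind.
\item[(ii)] If $a\in\OO\setminus(k+\m)$, then $v(a-\beta)\in\Delta\setminus vk$ for some $\beta\in k$. Indeed, all these values lie in $\Delta$. If they all lay in $vk$, then $k\langle a\rangle$ would be a larger field of the same kind.
\end{itemize}
Suppose $\OO\neq k+\m$. By (ii) there is $a_0>\R$ with $v(a_0)\in\Delta\setminus vk$. Let $a_i$ have these properties. Then $\log a_i\in\OO$, and by (i) the difference $\log a_i-\beta$ is infinite for every $\beta\in k$. By (ii) there is $\beta_i\in k$ such that $a_{i+1}=|\log a_i-\beta_i|$ has the same properties. Since $v(a_{i+1})\notin vk$,
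\begin{equation}\label{best}
a_{i+1}=O(|\log a_i-\beta|)\quad\mbox{for every }\beta\in k ,
\end{equation}
where $O(\cdot)$ refers to real constants. In particular $a_{i+1}=O(\log a_i)$.

The values $v(a_i)$ are $\Q$-independent over $vk$. Otherwise $v(a_i)=v(c)+\sum_{j>i}q_jv(a_j)$ for some $i$ and some positive $c\in k$. Then $\log a_i-\log c=O(\log a_{i+1})$, contrary to (\ref{best}). Hence $k\langle a_0,a_1,\dots\rangle$ has value group $vk\oplus\bigoplus_i\Q v(a_i)\subset\Delta$. It contains every $\log a_i=\beta_i\pm a_{i+1}$, so it is closed under $\log$. This contradicts maximality.
\end{proof}

Fix such a field $k$, and let $\st:\OO\to k$ be the projection. Constructible functions take values in $k$ at points with coordinates in $k$.

\subsection{Quasianalyticity and division}

A \emph{definable family of series} is a standard series $G=\sum G_\alpha(c)y^\alpha$ with the following properties: $c$ runs over a definable analytic manifold $V$, each $G_\alpha$ is definable, and the sum is analytic in $(c,y)$ near every point of $V\times\{0\}$. The sum is not required to be definable.

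\begin{definition}
An internal power series $g=\sum g_\alpha y^\alpha$ over $\K$, in finitely many variables, is tame if
\begin{itemize}
\item[\rm(T1)] $\sum|g_\alpha|r^{|\alpha|}\in\OO$ for some positive $r\in k$;
\item[\rm(T2)] $g_\alpha\in k$ for all standard $\alpha$;
\item[\rm(T3)] $g=G(c,\cdot)$ for some definable family $G$ and some $\K$-point $c$ of $V$.
\end{itemize}
\end{definition}

By the \emph{coefficients} of a tame series we mean those with standard indices. A tame series can be evaluated at every $y\in\m^n$, and $g(y)\in g(0)+\m$. Tame series form a $k$-algebra, since finitely many families can be put over the product of their bases. They are closed under partial derivatives and under substitution of tame series without constant term. For (T1) it suffices to decrease $r$, and (T2), (T3) are immediate.

\begin{lemma}\label{qa}
A tame series whose coefficients vanish is zero.
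\end{lemma}

\begin{proof}
Replace $V$ by an analytic cell of the least possible dimension which lies in $V$ and contains $c$. The zero set of $G_\alpha$ is definable and contains $c$, so it has the same dimension as $V$. As $G_\alpha$ is analytic and $V$ is connected, $G_\alpha=0$ on $V$. Thus $G=0$, and $g=0$ by transfer.
\end{proof}

The next lemma is the Grauert--Hironaka division theorem with parameters, cf.\ \cite{bm}. Fix a linear form $\ell$ with positive integer coefficients, and call $\ell(\alpha)$ the weight of $y^\alpha$.

\begin{lemma}\label{division}
Let $g_1,\dots,g_j$ be tame, each $g_i$ being $y^{\alpha_i}$ plus terms of greater weight. Every tame $f$ can be written as $f=\sum q_ig_i+q_0$ with tame $q_i$, where no monomial of $q_0$ is divisible by any $y^{\alpha_i}$.
\end{lemma}

\begin{proof}
Assign each monomial to the first $y^{\alpha_i}$ which divides it, if there is one. This defines a linear splitting $f=\sum Q_i(f)y^{\alpha_i}+Q_0(f)$. Put
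$$
\Theta f=\sum Q_i(f)(y^{\alpha_i}-g_i),\qquad\|f\|=\sum|f_\alpha|t^{\ell(\alpha)} .
$$
For a small positive $t\in k$, (T1) gives $\|f\|\in\OO$ and $\|y^{\alpha_i}-g_i\|\leq t^{\ell(\alpha_i)}/2$. Then $\Theta$ has norm at most $1/2$. The series $q_i=Q_i(\sum_{\nu\geq0}\Theta^\nu f)$ solve the problem and satisfy (T1).

Since $\Theta$ raises weights, each coefficient of $q_i$ is a polynomial over $\Z$ in finitely many coefficients of $f,g_1,\dots,g_j$. This gives (T2). For (T3), restrict the families to a common analytic cell on which the finitely many conditions on the low weight terms of the $g_i$ hold. The same construction applies to these families and gives definable coefficients. It converges uniformly for $c$ in a complex neighborhood of any point of the cell, so the result is analytic.
\end{proof}

In particular, a tame series with non-zero constant term is invertible. The Weierstrass division and preparation theorems also hold: for a divisor regular of order $\nu$ in $y_n$, give weight $1$ to $y_n$ and weight $\nu+1$ to the other variables.

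\section{Non-oscillation to all orders}\label{s5}

\subsection{The Bautin ideal}

Every finite subset of $\K$ lies in a subfield $\K_0$ of cardinality $2^{\aleph_0}$ such that
\begin{itemize}
\item[(K1)] $\K_0$ contains $\R$ and is closed under definable functions;
\item[(K2)] $\st(\K_0\cap\OO)\subset\K_0$;
\item[(K3)] $g(\mu)\in\K_0$ if $g$ is tame with coefficients in $\K_0$ and $\mu$ has coordinates in $\K_0\cap\m$.
\end{itemize}
Indeed, by Lemma \ref{qa} only $2^{\aleph_0}$ tame series have their coefficients in a given set of cardinality $2^{\aleph_0}$. It is therefore enough to iterate the three operations $\omega_1$ times. Fix such a field $\K_0$. A \emph{parameter} is a finite tuple in $\K_0\cap\m$.

\begin{definition}
Let $\sigma\in k^e$, $e\geq0$, and $s=(s_1,\dots,s_e)$. A tame series $\sum g_\alpha(s)y^\alpha$ is admissible at $\sigma$ if, for every standard $\alpha$, the function $g_\alpha(s)$ agrees near $s=0$ with a $\K_0$-definable function of $\sigma+s$. The point $\sigma$ is generic if every non-zero admissible series in $s$ alone has a non-zero constant term.
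\end{definition}

Admissible series form an algebra over $\K_0\cap k$. It is closed under partial derivatives, inversion of units, and rational linear changes of $y$. For $e=0$ the point $\sigma$ is generic. If $\sigma\in\K_0^e$, then all the coefficients of an admissible series lie in $\K_0$, by (K1).

\begin{lemma}\label{bautin}
Let $\sigma$ be generic, $G(s,u,\mu)$ admissible at $\sigma$, and $\mu^0$ a parameter. Then either $G(s,u,\mu^0)=0$ for all $s,u$ with coordinates in $\m$, or
$$
G(s,u,\mu^0)=c\,\tilde G(s,u,\tilde\mu^0)\quad\mbox{for all such }s,u,
$$
where $c\in\K^\times$, $\tilde\mu^0$ is a parameter, $\tilde G$ is admissible, and the series $\tilde G(0,u,0)$ is not zero.
\end{lemma}

\begin{proof}
Write $G=\sum G_{\beta\gamma}(\mu)s^\beta u^\gamma$. The Bautin ideal $J$ is the ideal generated by the $G_{\beta\gamma}$, with $\beta,\gamma$ standard, in the ring of tame series in $\mu$. If $J=0$ then $G=0$, so assume $J\neq0$.

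\emph{Step 1: a canonical basis of $J$.} Order the exponents by degree and then lexicographically. The least exponents of the non-zero elements of $J$ form a set $E$ which is stable under addition of exponents. It has finitely many minimal elements $\alpha_i$ for divisibility. Choose weights such that every exponent following $\alpha_i$ in the order has greater weight than $\alpha_i$.

Divide $\mu^{\alpha_i}$ by monic elements of $J$ with least exponents $\alpha_1,\alpha_2,\dots$, and subtract the remainder. We obtain $\phi_i\in J$ equal to $\mu^{\alpha_i}$ plus terms with exponents outside $E$. Its least exponent lies in $E$, so it is $\alpha_i$. Now divide any element of $J$ by the $\phi_i$. The remainder lies in $J$ and has no exponent in $E$, so it is zero by Lemma \ref{qa}.

\emph{Step 2: the coefficients of $\phi_i$ lie in $\K_0$.} Fix $\nu\geq|\alpha_i|$, and let $J_\nu$ be the $k$-vector space of $\nu$-jets of elements of $J$. It is spanned by the jets of the series $\mu^\kappa G_{\beta\gamma}$. Each of these is the value at $s=0$ of a vector of admissible series in $s$, all of whose coefficients lie in $J_\nu$. Namely, take the $\nu$-jet in $\mu$ of the coefficient of $u^\gamma$ in $\mu^\kappa\partial_s^\beta G/\beta!$.

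Choose such vectors $w_1(s),\dots,w_t(s)$ whose values at $0$ form a basis of $J_\nu$. By Lemma \ref{qa}, a linear form over $k$ which vanishes on $J_\nu$ vanishes on each $w_j(s)$ identically. So the $w_j(s)$ form a basis of $J_\nu\otimes\K$ for all small $s$. Their span agrees near $\sigma$ with a $\K_0$-definable map from a subset of $\K^e$ to a Grassmannian, and this map is constant near $\sigma$. By o-minimality, a definable map has only finitely many fibers with non-empty interior. Hence $J_\nu\otimes\K$ is defined over $\K_0$. The jet of $\phi_i$ is the only element of this space of the form $\mu^{\alpha_i}$ plus terms outside $E$. Its coefficients therefore lie in $\K_0$.

\emph{Step 3: division.} Divide $G$ by the $\phi_i$. The algorithm acts separately on each $G_{\beta\gamma}$, so $G=\sum\phi_i(\mu)G_i(s,u,\mu)$. Each coefficient of $G_i$ with respect to $(u,\mu)$ is a finite linear combination over $\K_0\cap k$ of those of $G$. Thus the $G_i$ are admissible.

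If all $\phi_i(\mu^0)$ vanish, we are in the first case. Otherwise let $c$ be one of them of maximal modulus. By (K2) and (K3),
$$
\phi_i(\mu^0)/c=\theta_i+\eta_i^0,\qquad\theta_i\in\K_0\cap k,\quad\eta_i^0\in\K_0\cap\m .
$$
Put $\tilde\mu=(\mu,\eta)$ and $\tilde G=\sum(\theta_i+\eta_i)G_i$. The required identity holds. The coefficient of $s^\beta u^\gamma$ in $\tilde G(s,u,0)$ is $\st(G_{\beta\gamma}(\mu^0)/c)$. If all these were zero, we would have $\phi(\mu^0)\in c\,\m$ for every $\phi\in J$, contrary to the choice of $c$. So some coefficient of $\tilde G(s,u,0)$ with respect to $u$ is a non-zero admissible series in $s$. As $\sigma$ is generic, it does not vanish at $s=0$.
\end{proof}

\subsection{Elimination of the variables}

A set $Y\subset\m^e\times\m^r$ is \emph{admissible at $\sigma$} if it is a finite Boolean combination of sets $\{G(s,u,\mu^0)>0\}$, with $G$ admissible at $\sigma$ and $\mu^0$ a parameter. A set is \emph{thin} if it is contained in an internal set which is countable in the internal sense. Images of thin sets under internal maps are thin. By transfer, a thin set contains no segment.

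\begin{proposition}\label{key}
Let $Y\subset\m^e\times\m^r$ be non-empty, thin and admissible at $\sigma\in k^e$. Then $\sigma\in\K_0^e$ and $Y\subset\K_0^{e+r}$.
\end{proposition}

\begin{proof}
We use induction on $(e,r)$ in the lexicographic order.

\emph{Case 1: $\sigma$ is not generic.} There is a non-zero admissible $f(s)$ with $f(0)=0$. By Lemma \ref{qa} it has finite order. Replacing $f$ by a derivative and renumbering, we may assume that $f(0)=0$ and $\partial f/\partial s_e(0)\neq0$. Write $s=(s',s_e)$ and $\sigma=(\sigma',\sigma_e)$. By Weierstrass preparation, the zero set of $f$ is the graph $s_e=\varphi(s')$ of a tame series with $\varphi(0)=0$.

We claim that $\sigma_e+\varphi(s')$ agrees near $0$ with a $\K_0$-definable function of $\sigma'+s'$. Take a $\K_0$-definable function representing $f$, and let $Z$ be the set of its zeros which are isolated on their vertical line. The fibers $Z_{x'}$ are finite, and near $\sigma$ the set $Z$ is the translated graph. Suppose that $\sigma_e$ is the $j$th point of $Z_{\sigma'}$. Choose a $\K_0$-definable cell $V\ni\sigma'$ on which the $j$th point $\xi(x')$ of $Z_{x'}$ exists and is continuous. Choose definably $\pi(x')\in V$ with $|\pi(x')-x'|\leq2\dist(x',V)$; this is possible near $\sigma'$, as $V$ is locally closed. Then $\xi(\pi(x'))\to\sigma_e$ as $x'\to\sigma'$. So for $x'$ near $\sigma'$ the point of $Z_{x'}$ closest to $\xi(\pi(x'))$ is the one on the graph. This proves the claim.

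The substitution $s_e=\varphi(s')+u_{r+1}$ therefore takes series admissible at $\sigma$ to series admissible at $\sigma'$. It identifies $Y$ with a thin admissible subset of $\m^{e-1}\times\m^{r+1}$. By induction, $\sigma'$ and all the points of this subset have coordinates in $\K_0$. By the claim and (K1), $\sigma_e$ and the coefficients of $\varphi$ lie in $\K_0$. By (K3), $Y\subset\K_0^{e+r}$.

\emph{Case 2: $\sigma$ is generic and $r=0$.} By Lemma \ref{bautin}, each function $G(s,\mu^0)$ is either zero or a constant multiple of a unit. It has constant sign on $\m^e$, so $Y=\m^e$. Since $Y$ is thin, $e=0$, and there is nothing to prove.

\emph{Case 3: $\sigma$ is generic and $r>0$.} By Lemma \ref{bautin} we may assume that $G(0,u,0)\neq0$ for each series $G$ defining $Y$. After a common rational linear change of $u=(u',u_r)$, each $G$ is regular in $u_r$, of some order $\nu\geq0$. Then $G$ is the product of a tame unit and a polynomial
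$$
W=u_r^\nu+\sum_{j<\nu}W_j(s,u',\mu)u_r^j,\qquad W_j(0)=0 .
$$
The $W_j$ are admissible. Indeed, by genericity the coefficients of $u_r^j$, $j<\nu$, in $G(s,0,u_r,0)$ vanish identically in $s$, and the coefficient of $u_r^\nu$ is a unit. Formal Weierstrass division in the variables $(u,\mu)$ can thus be carried out over the ring of admissible series in $s$. It gives the same $W_j$, by the uniqueness of formal division and Lemma \ref{qa}.

Units have constant sign, so $Y$ is defined by sign conditions on the polynomials $W$ at $\mu=\mu^0$. For $s,u'$ with coordinates in $\m$, all their roots in $\K$ lie in $\m$. The set $\m$ is convex and has no endpoints. Hence a system of sign conditions has a solution $u_r\in\m$ if and only if it has a solution $u_r\in\K$. By the Tarski--Seidenberg theorem, the projection $Y'\subset\m^e\times\m^{r-1}$ of $Y$ is defined by sign conditions on integer polynomials in the $W_j$. It is therefore admissible, and it is non-empty and thin.

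By induction $\sigma\in\K_0^e$ and $Y'\subset\K_0^{e+r-1}$. Let $(s,u',u_r)\in Y$. By (K3), the polynomials $W(s,u',\cdot,\mu^0)$ have coefficients in $\K_0$. One of them vanishes at $u_r$, for otherwise $Y$ would contain a segment. As $\K_0$ is real closed, $u_r\in\K_0$.
\end{proof}

\subsection{Proof of Theorem \ref{th3}}

Suppose that the theorem is false. Then for each $N\geq2$ there are $\delta,b,p$ as in its statement, and $N$ distinct points $x_i$ with the listed properties. Put $a_i=(b,x_i)$ and $\Phi_i=\sum_j(F_{a_i,j})^2$, the sum of the squares of the components. Then $x_i$ is a strict local minimum of $\Phi_i(p,\cdot)$. For small $w\in\R^d$, the function $\Phi_i(p,x)-\langle w,x\rangle$ has a local minimum near $x_i$. By Sard's theorem we can choose $w$ with $|w|\leq\delta^N$, and distinct points $\tilde x_i$ with $|\tilde x_i-x_i|\leq\delta^N$, such that
\begin{equation}\label{crit}
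\partial_x\Phi_i(p,\tilde x_i)=w,\qquad\det\partial_x^2\Phi_i(p,\tilde x_i)\neq0 .
\end{equation}

By transfer, such data exist in $\K$ for an infinite $N$. Take
$$
\OO=\{c\in\K:\ |c|\leq\delta^{-j}\mbox{ for some standard }j\},
$$
so that $0\neq\delta^N\in\m$. Choose $k$ by Lemma \ref{section}, and choose $\K_0$ containing the coordinates of $p$ and $w$. By (a), the points $b,p,x_i,\tilde x_i$ have coordinates in $\OO$. Put $\bar p=\st p=\st b$. The number $\dist(\bar p,B)$ lies in $k$, since the distance is a subanalytic function. It also lies in $\m$, so it is zero, and $\bar p\in B$ because $B$ is closed. By (K2), $\bar p\in\K_0^m$ and $(p-\bar p,w)$ is a parameter.

Fix $i\leq N$ and put $\sigma=\st x_i=\st\tilde x_i$. The point $(\bar p,\sigma)$ differs from $a_i$ by an element of $\m^{m+d}$, while $\rho(a_i)\geq\delta$. By (b), it belongs to $A$, and so does $(\bar p,x)$ for all $x$ near $\sigma$. Consider the Taylor series
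$$
(s,\mu)\mapsto F_{a_i}(\bar p+\mu,\sigma+s).
$$
Its components satisfy (T1), by (a) and the Cauchy estimates. They satisfy (T2), by (b), (c) and Lemma \ref{section}. They satisfy (T3), with the family $G(a,y)=F_a(a+y)$ over an analytic cell of $A$ containing $(\bar p,\sigma)$. Finally, by (b) and (c), their coefficients with respect to $\mu$ are definable functions of $(\bar p,\sigma+s)$. So they are admissible at $\sigma$.

Let $Y$ be the set of $s\in\m^d$ such that (\ref{crit}) holds with $\sigma+s$ in place of $\tilde x_i$. It is admissible at $\sigma$ and contains $\tilde x_i-\sigma$. It is thin, since the non-degenerate solutions of a system of $d$ equations in $d$ unknowns form a countable set. Proposition \ref{key} gives $\tilde x_i\in\K_0^d$.

The field $\K_0$ does not depend on $i$. Thus the infinite internal set $\{\tilde x_1,\dots,\tilde x_N\}$ has cardinality at most $2^{\aleph_0}$, which contradicts saturation. Theorem \ref{th3} is proved. \hfill$\Box$

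\begin{thebibliography}{99}

\bibitem{bn} S. Benditkis, D. Novikov, On the number of zeros of Melnikov functions, \emph{Ann. Fac. Sci. Toulouse Math.} 20 (2011), 465--491.

\bibitem{bm} E. Bierstone, P. Milman, Relations among analytic functions I, \emph{Ann. Inst. Fourier} 37 (1987), 187--239.

\bibitem{bny} G. Binyamini, D. Novikov, S. Yakovenko, On the number of zeros of Abelian integrals, \emph{Invent. Math.} 181 (2010), 227--289.

\bibitem{bz} M. Bobie\'nski, H. \.Zo\l\k{a}dek, A counterexample to a multidimensional version of the weakened Hilbert's 16th problem, \emph{Mosc. Math. J.} 7 (2007), 1--20.

\bibitem{cm} R. Cluckers, D. J. Miller, Stability under integration of sums of products of real globally subanalytic functions and their logarithms, \emph{Duke Math. J.} 156 (2011), 311--348.

\bibitem{clr} G. Comte, J.-M. Lion, J.-P. Rolin, Nature log-analytique du volume des sous-analytiques, \emph{Illinois J. Math.} 44 (2000), 884--888.

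\bibitem{dd} J. Denef, L. van den Dries, $p$-adic and real subanalytic sets, \emph{Ann. of Math.} 128 (1988), 79--138.

\bibitem{dls} G. Dong, C. Liu, Y. Sun, A polynomial bound for the zeros of Abelian integrals, arXiv:2612.22725.

\bibitem{dmm} L. van den Dries, A. Macintyre, D. Marker, The elementary theory of restricted analytic fields with exponentiation, \emph{Ann. of Math.} 140 (1994), 183--205.

\bibitem{dm} L. van den Dries, C. Miller, On the real exponential field with restricted analytic functions, \emph{Israel J. Math.} 85 (1994), 19--56.

\bibitem{fp} J.-P. Fran\c{c}oise, C. Pugh, Keeping track of limit cycles, \emph{J. Differential Equations} 65 (1986), 139--157.

\bibitem{gab} A. Gabrielov, Projections of semi-analytic sets, \emph{Funct. Anal. Appl.} 2 (1968), 282--291.

\bibitem{gav} L. Gavrilov, Higher order Poincar\'e--Pontryagin functions and iterated path integrals, \emph{Ann. Fac. Sci. Toulouse Math.} 14 (2005), 663--682.

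\bibitem{gav0} L. Gavrilov, Cyclicity of period annuli and principalization of Bautin ideals, \emph{Ergodic Theory Dynam. Systems} 28 (2008), 1497--1507.

\bibitem{gn} L. Gavrilov, D. Novikov, On the finite cyclicity of open period annuli, \emph{Duke Math. J.} 152 (2010), 1--26; arXiv:0807.0512.

\bibitem{gra} H. Grauert, On Levi's problem and the imbedding of real-analytic manifolds, \emph{Ann. of Math.} 68 (1958), 460--472.

\bibitem{kho} A. Khovanskii, Real analytic manifolds with the property of finiteness, and complex Abelian integrals, \emph{Funct. Anal. Appl.} 18 (1984), 119--127.

\bibitem{oai} OpenAI, Uniform bounds for planar polynomial limit cycles, preprint, September 2026, github.com/openai/math.

\bibitem{rous} R. Roussarie, \emph{Bifurcations of planar vector fields and Hilbert's sixteenth problem}, Progress in Mathematics 164, Birkh\"auser, 1998.

\bibitem{tuc} W. Tucker, A rigorous ODE solver and Smale's 14th problem, \emph{Found. Comput. Math.} 2 (2002), 53--117.

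\bibitem{var} A. Varchenko, Estimate of the number of zeros of an Abelian integral depending on a parameter and limit cycles, \emph{Funct. Anal. Appl.} 18 (1984), 98--108.

\end{thebibliography}

\end{document}
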